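\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{problem}[theor]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theor]{Definition}
\numberwithin{equation}{section}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{Sharp thresholds for the $d$-critical anisotropic bootstrap percolation models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Infect each vertex of $[L]^d$ independently with probability $p$, and join each vertex to the $a_l$ closest vertices in each of the directions $\pm e_l$, where $a_1\le\dots\le a_d$. A vertex becomes infected, for ever, once it has $r$ infected neighbours. For $a_2+\dots+a_d<r\le a_1+\dots+a_d$, Blanquicett found the order of magnitude of the $(d-1)$-times iterated logarithm of the critical length. We determine this quantity up to a factor $1+o(1)$, for every $d\ge2$, every $(a_1,\dots,a_d)$ and every $r$ in that range, and we evaluate the constant for two infinite classes of models. This proves the sharp threshold conjectures of van Enter and Fey, and disproves their monotonicity conjecture in three dimensions.
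\end{abstract}

\maketitle

\section{Introduction}

Bootstrap percolation goes back to Chalupa, Leath and Reich~\cite{CLR}. A set $A$ of vertices of a graph is infected at time zero, a healthy vertex becomes infected once it has $r$ infected neighbours, and no vertex recovers. The set $[A]$ of eventually infected vertices is the \emph{closure} of $A$.

Fix positive integers $a_1\le\dots\le a_d$. In the $\mathcal N_r^{a_1,\dots,a_d}$-\emph{model}, two sites of $[L]^d$ are neighbours if they differ by $\pm te_l$ for some $l\in[d]$ and $t\in[a_l]$. We call $a_l$ the \emph{range} of direction $l$. Under $\p$, each site belongs to $A$ independently with probability $p$, and the \emph{critical length} is
\[
L_c(\mathcal N_r^{a_1,\dots,a_d},p):=\min\big\{L:\p([A]=[L]^d)\ge1/2\big\}.
\]

For $a_1=\dots=a_d=1$, the order of the appropriate iterated logarithm of $L_c$ was found by Aizenman and Lebowitz~\cite{AL}, Cerf and Cirillo~\cite{CC} and Cerf and Manzo~\cite{CM}. Its asymptotic value, known as the \emph{sharp threshold}, was found by Holroyd~\cite{H} for $d=2$, by Balogh, Bollob\'as and Morris~\cite{BBM} for $d=3$, and by Balogh, Bollob\'as, Duminil-Copin and Morris~\cite{BBDM} in general.

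For longer ranges, the sharp thresholds that we know of are all two-dimensional. Holroyd, Liggett and Romik~\cite{HLR} treated $\mathcal N_{a+1}^{a,a}$, and Duminil-Copin and Hartarsky~\cite{DH} a large class of symmetric isotropic rules. Duminil-Copin and van Enter~\cite{DE} treated $\mathcal N_3^{1,2}$. Their method extends to $\mathcal N_{b+1}^{1,b}$; see~\cite{DEH}, where further terms are also obtained. The universality theorems of~\cite{BDMS} and~\cite{BBMS} apply to much more general rules, but leave an undetermined constant factor when $d=2$ and an undetermined exponent when $d\ge3$. Sharp thresholds for planar rules supported on the axes are asked for in~\cite[Problem~7.2]{Duarte}.

\subsection{Sharp thresholds on $[L]^d$}
Set $s_d:=a_2+\dots+a_d$ and, for $i\in[a_1]$,
\[
\lambda_i(p):=\begin{cases}p^{-i}&\text{if }a_1=a_2,\\ p^{-i}(\log p)^2&\text{if }a_1<a_2.\end{cases}
\]
Extending work of van Enter and Hulshof~\cite{EH} and of van Enter and Fey~\cite{EF}, Blanquicett~\cite{B} showed that
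\begin{equation}\label{coarse}
L_c\big(\mathcal N_{s_d+i}^{a_1,\dots,a_d},p\big)=\exp_{(d-1)}\Theta(\lambda_i(p)),
\end{equation}
where $\exp_{(m)}$ is the $m$-times iterated exponential. In the language of~\cite{B}, these models are $d$-\emph{critical}. Our main result is that each of them has a sharp threshold.

\begin{theor}\label{main}
For all $d\ge2$, $a_1\le\dots\le a_d$ and $i\in[a_1]$, there is a constant $\mu=\mu(a_1,\dots,a_d,i)\in(0,\infty)$ such that, as $p\to0$,
\[
L_c\big(\mathcal N_{s_d+i}^{a_1,\dots,a_d},p\big)=\exp_{(d-1)}\big((\mu+o(1))\lambda_i(p)\big).
\]
\end{theor}

The constant is defined in Section~\ref{sec:const} as the value of an optimization problem, which can often be solved. Say that $Y\subset\Z$ \emph{percolates} if its closure in the one-dimensional $\mathcal N_i^{a_1}$-model is $\Z$. Let $\kappa_0$ be the number of percolating sets of size $i$ up to translation. Let $\kappa_1$ be the number of percolating sets $Y$ of size $i$ with $0\in Y\subset[-a_1,a_1]$, and put
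\[
\kappa:=\kappa_0+s_d\kappa_1 .
\]
For example, $\kappa=s_d+1$ if $i=1$, and $\kappa=2a_1(s_d+1)$ if $i=2$.

\begin{theor}\label{explicit}
\textup{(a)} If $a_1=a_2$ and $i\ge2$, then $\mu=\pi^2/(6\kappa)$.

\textup{(b)} If $a_1<a_2$, then $\mu\le(a_2-a_1)^2/(4\kappa)$. Equality holds if $i=a_1$. The inequality is strict if $i=1$ and $a_2=a_1+1\ge5$.
\end{theor}

Van Enter and Fey~\cite[Section~3]{EF} conjectured Theorem~\ref{main} for $i=a_1$ and $d\in\{2,3\}$. They also made two monotonicity conjectures for $i=a_1$. The first is that for $d=2$ the constant increases with $a_2>a_1$, and Theorem~\ref{explicit} confirms it. The second is that for $d=3$ the threshold length cannot decrease when $a_2$ increases and $a_1,a_3$ do not decrease. This is false, since the ranges $(1,2,2)$ give $\mu=1/20$ and the ranges $(1,3,17)$ give $\mu=1/21$.

\subsection{Outline of the proof}
As in~\cite{CC,BBM}, the critical length is governed by the probability that a planar droplet forms on a two-dimensional face of a large infected block. If the two ranges on the face are equal, we estimate this probability by Holroyd's variational method~\cite{H}. We use helping sets as in~\cite{DH}, and a one-step form of Holroyd's hierarchies in the spirit of~\cite{BBMS}.

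If the ranges differ, the droplet pays for each new column, and its columns allow it to grow vertically at negligible cost~\cite{EH,DE}. The main new difficulty arises when $i<a_1$. One group of sites may then create many columns cheaply, and a droplet may leave columns out and fill them later. We describe all these strategies by a combinatorial problem that does not involve $p$. The upper bound needs strategies that grow from one side, whereas the lower bound produces strategies that are helped from both sides. Lemma~\ref{onewall} converts the second kind into the first.

The proof does not use~\eqref{coarse}. We use Poisson approximation and the Harris and BK inequalities (see~\cite{G}): for increasing events, $\p(E\circ F)\le\p(E)\p(F)\le\p(E\cap F)$, where $E\circ F$ means that $E$ and $F$ are witnessed by disjoint subsets of $A$.

\section{The constant}\label{sec:const}

From now on $r=s_d+i$, $\rho:=a_d$ and $\ell:=\log(1/p)$. Distances are in the maximum norm, $p$ is sufficiently small, constants do not depend on $p$, and we omit immaterial rounding.

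Fix a pair $J\subset[d]$ of directions, with ranges $a\le b$. Write a site as $(x,y,z)$, where $x$ has range $a$, $y$ has range $b$, and $z\in\Z^{d-2}$. Set
\[
\sigma:=a_1+\dots+a_d-a,\qquad \alpha:=r-\sigma=i+a-a_1\in[a],\qquad\beta:=\alpha+b-a\in[b].
\]
A \emph{row} is a line in the $x$-direction, indexed by $(y,z)$. A \emph{level} consists of the sites with a given $y$, and a \emph{column} of those with a given $x$. The \emph{planar process} is the $\mathcal N^{a,b}_{b+\alpha}$-model on $\Z^2$. Note that $b+\alpha=a+\beta$.

\subsection{Helping sets}

\begin{defi}
Let $H\subset\Z$, and let $Z\subset\Z\times\Z_{\ge0}^{d-1}$ consist of $\alpha$ sites whose first coordinates span the interval $[x_-,x_+]$. Infect $Z$, and then repeatedly infect any site of $H\times\{0\}$ that has $\alpha$ infected neighbours. We call $Z$ \emph{$H$-helping} if this infects a site $(x,0)$ with $x\notin[x_--a,x_++a]$. Helping sets for other rows and orthants are defined by translation and reflection. \emph{Helping} alone means $\Z$-helping.
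\end{defi}

An $H$-helping set lies in the neighbourhood of a site of $H\times\{0\}$, so there are $O(|H|)$ of them. The property is increasing in $H$, and depends only on $H\cap[x_--2a,x_++2a]$. Say that $H$ is \emph{dense} in an interval $I$ if any $a$ consecutive integers of $I$ include at least $\alpha$ elements of $H$.

\begin{lemma}\label{dense}
If $H\subset I$ is dense in $I$, then an $H$-helping set infects all of $H\times\{0\}$.
\end{lemma}

\begin{proof}
The first site infected outside $[x_--a,x_++a]$ has $\alpha$ infected neighbours in $H\times\{0\}$, all on one side. These $\alpha+1$ sites span an interval of diameter at most $a$, in which every element of $H$ becomes infected. So $\alpha$ consecutive elements of $H$ are infected. By density, any $\alpha+1$ consecutive elements of $H$ are mutual neighbours, so the infection spreads both ways.
\end{proof}

Let $\kappa_J$ be the number of helping sets up to translation in $x$. Suppose that $v$ is the first site infected by $Z$. The sites of $Z$ off the row of $v$ lie among $\sigma$ positions, and are adjacent to no other site of that row. If there are two or more of them, the process stops after $v$. Counting the sets with no such site and with exactly one, we get $\kappa_J=\kappa$ whenever $a=a_1$. We also see that, for $\alpha\ge2$, a helping set meets its row.

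\subsection{Isotropic pairs}
Let $a=b$. Take $xp^{-\alpha}$ consecutive columns, and let $P_T(x)$ be the limit, as $p\to0$, of the probability that $A$ contains in these columns a helping set for each row $(y,0)$ with $y\in[T]$. The limit exists and is continuous and increasing in $x$. Indeed, the numbers of $x$-translates in $A$ of inequivalent $\alpha$-sets converge to independent Poisson variables of mean $x$.

By Harris and by independence, $P_{T+T'+a}\le P_TP_{T'}\le P_{T+T'}$. Fekete's lemma gives a function $g$ such that
\begin{equation}\label{g}
e^{-(T+a)g(x)}\le P_T(x)\le e^{-Tg(x)}\qquad\text{for all }T.
\end{equation}
It follows that $g$ is continuous and non-increasing. It is positive and integrable because $P_1(x)=1-e^{-\kappa_Jx}$. Following~\cite{H}, define
\begin{equation}\label{muiso}
\mu_J:=\frac12\inf_\gamma\int_\gamma g(y)\,dx+g(x)\,dy,\qquad\Lambda_J:=\mu_Jp^{-\alpha},
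\end{equation}
where $\gamma$ runs over the coordinatewise non-decreasing, piecewise linear paths from $(0,0)$ to $(\infty,\infty)$. Clearly $g(1)/2\le\mu_J\le\int_0^\infty g$.

\subsection{Anisotropic pairs}
Let $a<b$. Here we run the planar process in a strip $I\times\Z$, where $I$ is a finite interval. The $a$ columns to the left of $I$, and possibly the $a$ columns to its right, are fully infected. We call these groups of columns \emph{walls}.

A \emph{patch} is a finite set $Z\subset I\times\Z$, and its \emph{band} is the smallest interval of rows containing it. Let $H$ be a set of full columns that includes the walls, and let $h(x)$ be the number of elements of $H$ within distance $a$ of $x$. Start from $(H\times\Z)\cup Z$ and allow infections only in the band of $Z$. We say that $Z$ \emph{triggers} $x\in I\setminus H$ if, in the end, some $b$ consecutive sites of column $x$ include at least $b+\alpha-h(x)$ infected ones. This forces $h(x)\ge\alpha$. A column with $h(x)\ge b+\alpha$ counts as triggered without any patch.

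Given a family $\cZ$ of patches, start from the walls and add triggered columns one at a time for as long as possible. We say that $\cZ$ \emph{produces} the added columns. The result depends neither on the order nor on the vertical positions of the patches.

\begin{lemma}\label{columns}
\textup{(a)} Suppose that $Z$ triggers $x$. If $Z$ is infected, and the columns of $H$ are infected along an interval of at least $3b$ rows containing the band of $Z$, then column $x$ becomes infected along that interval.

\textup{(b)} Suppose that the bands of the patches of $\cZ$ are more than $2b$ apart, and let $H$ consist of the walls and the columns produced. Then the closure of $\bigcup\cZ$ consists of $H\times\Z$ and, for each $Z\in\cZ$, the sites that $(H\times\Z)\cup Z$ infects within the band of $Z$.
\end{lemma}

\begin{proof}
For (a), slide the window of $b$ sites along column $x$. Each site that enters is infected, so the number of infected sites in the window never drops. After $b$ steps the window is full, and the infection runs both ways. For (b), the set described is infected by (a). It is closed, because no site has neighbours in two bands, and a new infection outside the bands would trigger its column.
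\end{proof}

We give each patch a \emph{label} $\tau(Z)\in[\alpha,\beta]$, and set
\[
\cost(\cZ):=\sum_{Z\in\cZ}\max\{|Z|-\tau(Z),0\}.
\]
The reason is that a vertical translate of $Z$ appears among $p^{-\tau}$ rows with probability of order $p^{\max\{|Z|-\tau,0\}}$.

\begin{defi}
A \emph{brick} $\cB$ of width $w\ge a$ is a finite labelled family of patches in $[w]\times\Z$ which, with a left wall only, produces the last $a$ columns of $[w]$. Let $H_\cB(\eta)$ be the set produced by the patches of label at most $\eta$. The brick is \emph{born} at the least $\eta$ for which $H_\cB(\eta)$ contains the last $a$ columns. Its \emph{capacity} at time $\eta$ is $0$ before birth, and from birth on it is the number of $H_\cB(\eta)$-helping sets lying in the columns $[w]$.

A \emph{plan} of size $N>0$ is a finite collection of bricks whose total capacity is at least $N(\eta-\alpha)$ at every time $\eta\in[\alpha,\beta]$. We define
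\begin{equation}\label{muani}
\mu_J:=\frac12\inf_{\text{plans}}\frac{\text{total cost}}{\text{size}},\qquad\Lambda_J:=\mu_Jp^{-\alpha}\ell^2 .
\end{equation}
\end{defi}

The first column added at or to the right of $x$ has $\alpha$ full columns in $[x-a,x)$. Hence, from birth on, the wall together with $H_\cB(\eta)$ is dense in $[1-a,w]$.

Suppose that for each $\eta$ and all large $w$ some brick produces all of $[w]$ by time $\eta$ at cost $\phi(\eta)w+O(1)$, where $\phi$ is continuous. Its capacity is then $\kappa_Jw-O(1)$. Taking one such brick at each point of a fine, evenly spaced grid of times gives
\begin{equation}\label{phi}
2\mu_J\le\frac1{\kappa_J}\int_\alpha^\beta\phi(\eta)\,d\eta .
\end{equation}
One patch of $\beta$ consecutive sites in each column gives $\phi(\eta)=\beta-\eta$. Thus $\mu_J\le(b-a)^2/(4\kappa_J)$.

To see that $\mu_J>0$, take a brick born by time $\beta-1/2$, and a strip of $2a$ of its columns (all of them if $w<2a$). A site of the strip has at most $a$ infected neighbours outside it. So the patch that first triggers a column of the strip has at least $\beta$ sites in the strip. Summing over disjoint strips, the brick costs at least $w/(8a)$. Its capacity is $O(w)$, and in a plan of size $N$ such bricks have total capacity at least $N/2$. Hence $\mu_J>0$.

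\subsection{The value of $\mu$}
Put $\Lambda:=\min_J\Lambda_J$. For small $p$ we have $\Lambda=\mu\lambda_i(p)$, where
\[
\mu:=\mu_{\{1,2\}}\quad\text{if }a_1=a_2,\qquad\qquad\mu:=\min_{l\ge2}\mu_{\{1,l\}}\quad\text{if }a_1<a_2 .
\]

\begin{proof}[Proof of Theorem~\ref{explicit}]
(a) Since $\alpha\ge2$, a set is helping for at most one of the rows $(y,0)$. So $P_T=P_1^T$, and $g(x)=-\log(1-e^{-\kappa x})$ is convex. As in~\cite{H}, the diagonal is then optimal. Indeed, let $V(x,y)=V(y,x)=2\int_0^xg+(y-x)g(x)$ for $x\le y$. Convexity gives $\partial_xV\le g(y)$ and $\partial_yV\le g(x)$, so every path has integral at least $2\int_0^\infty g=\pi^2/(3\kappa)$.

(b) The inequality was proved above. Let $J=\{1,l\}$ and $\alpha=a$, so that $\beta=b$. In a brick, the columns must now be added from left to right, and all are present at birth. Suppose that $Z$ triggers $x$. Then $Z$ has at least $b-a$ sites in column $x$, since the first new infection there has at most $2a$ horizontal neighbours. Similarly, $Z$ has at least $b$ sites in the columns from $x$ onwards. So a patch that triggers $m$ columns has at least $b+(m-1)(b-a)$ sites. If its label is at most $\tau$, where $\tau\ge a$, it costs at least $m(b-\tau)$.

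A brick of width $w$ born at $\tau$ therefore costs at least $w(b-\tau)$, and its capacity is at most $\kappa w$. If $w(\eta)$ is the total width born by time $\eta$ in a plan of size $N$, the plan costs at least
\[
\int_a^bw(\eta)\,d\eta\ge\int_a^b\frac{N(\eta-a)}\kappa\,d\eta=\frac{N(b-a)^2}{2\kappa}.
\]
So $\mu_J=(a_l-a_1)^2/(4\kappa)$, which is least for $l=2$.

Finally, let $\alpha=1$, $b=a+1$ and $a\ge4$. Consider the single patch formed by the sites $(x,0)$ with $x\equiv0,1\pmod a$ and the sites $(x,1)$ with $x\equiv0\pmod a$. In each successive column, $(x,0)$ and then $(x,1)$ become infected, which triggers the column. The last $a$ columns need $O(1)$ further sites. Thus~\eqref{phi} holds with $\phi(\eta)=\min\{2-\eta,3/a\}$, and the inequality is strict.
\end{proof}

\section{Upper bounds}

The upper bound in Theorem~\ref{main} follows from the next statement.

\begin{prop}\label{upper}
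Fix $\eps>0$. If $L\ge\exp_{(d-1)}((1+\eps)\Lambda)$, then $\p([A]=[L]^d)\to1$ as $p\to0$.
\end{prop}

For any $J\subset[d]$, a \emph{$J$-box}, or \emph{$|J|$-box}, is a box of thickness one in the directions outside $J$. By its sides we mean those in $J$. It is \emph{good} if its own sites of $A$ fill it when the threshold is lowered by $\sum_{l\notin J}a_l$. An infected box with sides at least $\rho$ infects any adjacent good face. This has the following consequence.
\begin{enumerate}
\item[$(*)$] Let $Q$ be an $m$-box with sides at least $s\ge\rho$. If one $m$-cube of side $s$ in $Q$ is infected, and all $(m-1)$-cubes of side $s$ in $Q$ are good, then $Q$ is filled.
\end{enumerate}
Set $E_1:=p^{-2\rho}$ and, for $m\ge2$, set $\theta_m:=\frac12p^{E_{m-1}^m}$ and $E_m:=\theta_m^{-4}$.

\begin{lemma}\label{crude}
There is $c>0$ such that the following hold for $m\le d$.
\begin{enumerate}
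\item[\textup{(a)}] An $m$-cube of side $t\ge E_m$ is good with probability at least $1-\exp(-t^c)$.
\item[\textup{(b)}] For $m\ge2$, an infected $m$-cube of side at least $E_{m-1}$ fills any given $m$-cube containing it, on an increasing event of probability $1-o(1)$. In particular, an $m$-cube of side at least $E_{m-1}$ is good with probability at least $\theta_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $1$-box containing $\rho$ consecutive sites of $A$ is good, which gives (a) for $m=1$. Assume (a) for $m-1$. To grow a cube from side $s$ to side $s+1$ we add $m$ faces, each a union of at most $2^m$ cubes of side $s$. Since $\sum_{s\ge E_{m-1}}\exp(-s^c)=o(1)$, (b) follows. For (a), apply $(*)$ with $s=\sqrt t$. The failure probability is at most $(1-\theta_m)^s+mt^m\exp(-s^c)$, and $\theta_m\ge t^{-1/4}$. This suffices after decreasing $c$.
\end{proof}

To obtain the right constant we must also use sites above the box. In the \emph{assisted process} on a $J$-box, the threshold of a site $v$ is lowered further by the number of sites $v+te_l\in A$ with $l\notin J$ and $t\in[a_l]$. The box is \emph{fine} if this process fills it.

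\begin{lemma}\label{nucleate}
Fix a pair $J$ and $\eps>0$. With probability at least $\exp(-(2+\eps)\Lambda_J)$, the assisted process in a $J$-square of side $3E_1$ infects a certain fixed square of side $E_1$.
\end{lemma}

\begin{proof}
All events below are increasing, so we may multiply their probabilities. It is enough to obtain $O(\eps)$ in place of $\eps$.

\emph{The case $a=b$.} Put $q=p^{-\alpha}$ and start from an $a\times a$ square contained in $A$. A square of side $s$ grows to side $s+1$ with probability at least $(1-e^{-\lfloor s/a\rfloor/q})^2$. For small $\delta$ and large $B$, the product of these bounds over $a\le s\le\delta q$ and $s\ge Bq$ is at least $e^{-\eps q}$.

For the intermediate sizes, take a nearly optimal path in~\eqref{muiso}. Replacing it by its coordinatewise maximum with $(\delta,\delta)$ does not increase the integral. So there is a finite staircase, from $(\delta,\delta)$ to a point with both coordinates at least $B$, whose integral is at most $2\mu_J+\eps$. By Lemma~\ref{dense}, a rectangle of width $xq$ gains $uq$ rows with probability at least $(P_T(x)-o(1))^{\lceil uq/T\rceil}$. For large $T$ this is at least $e^{-(1+\eps)g(x)uq}$, by~\eqref{g}. Horizontal steps are symmetric, and the claim follows.

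\emph{The case $a<b$.} Put $n=p^{-\alpha}\ell$. Take a plan of size $N$ and cost at most $(2\mu_J+\eps)N$. To the right of a wall, place $(1+\eps)n/N$ copies of each brick side by side, in order of birth. Let $\alpha=\tau_1<\dots<\tau_T$ list $\alpha$ and the labels, and put $\tau_{T+1}=\beta+\eps/2$. We require the following.
\begin{enumerate}
\item[(i)] The first $p^{-\alpha}$ rows of the wall lie in $A$.
\item[(ii)] Each patch $Z$ of each copy has a vertical translate in $A$ within the first $p^{-\tau(Z)}$ rows.
\item[(iii)] For $t\in[T]$, each row $y\in(p^{-\tau_t},p^{-\tau_{t+1}}]$ has in $A$ one of the helping sets counted by the capacities at time $\tau_t$.
\end{enumerate}
Then, by induction on $t$, the columns $H_\cB(\tau_t)$ of all copies born by time $\tau_t$ are infected up to height $p^{-\tau_{t+1}}$. Indeed, Lemma~\ref{columns}(a) infects them up to height $p^{-\tau_t}$, each copy providing the wall for the next. They form a dense set, so Lemma~\ref{dense} extends them row by row.

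Conditions (i) and (ii) have probability at least $e^{-O(n)}p^{(1+\eps)(2\mu_J+\eps)n}$. The capacity of the plan is constant between labels, so at time $\tau_t$ it is at least $N(\min\{\tau_{t+1},\beta\}-\alpha)$. A copy of capacity $m$ supplies a given row with probability $(m+o(1))p^\alpha$, independently of the other copies. So a row in (iii) fails with probability at most $p^{\tau_{t+1}-\alpha}$, and (iii) has probability $e^{-O(p^{-\alpha})}$.

We now have $a$ consecutive infected columns of height $p^{-\beta-\eps/2}$. With high probability, each of the next $E_1$ columns has $\beta$ consecutive sites of $A$ below this height, and each of the first $E_1$ rows has $\alpha$ consecutive sites of $A$ within these columns. This fills the required square.
\end{proof}

The passage to higher dimensions first elongates the droplet and then widens it, as in~\cite{EF,B}.

\begin{proof}[Proof of Proposition~\ref{upper}]
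Choose $J_2\subset\dots\subset J_d$ with $|J_m|=m$ and $\Lambda_{J_2}=\Lambda$. Write $N_m(\eps)=\exp_{(m-1)}((1+\eps)\Lambda)$. Then
\[
E_{m-1}=N_m(\eps)^{o(1)},\qquad N_m(\eps)\le E_m,\qquad\log E_m\le E_{m-1}^{m+1}.
\]
We prove two statements by induction on $m$, for all $\eps>0$.
\begin{enumerate}
\item[$(S_m)$] With probability at least $N_m(\eps)^{-m}$, the assisted process in a $J_m$-cube of side $E_{m-1}^4$ infects a fixed cube of side $E_{m-1}$.
\item[$(F_m)$] A $J_m$-cube of side $N_m(\eps)$ is fine with probability at least $1-E_m^{-4}$.
\end{enumerate}
Lemma~\ref{nucleate} gives $(S_2)$. The proposition follows from $(F_d)$ and Lemma~\ref{crude}(b).

Assume $(S_m)$, and let $s=E_{m-1}^C$ with $C$ large. By Lemma~\ref{crude}(b), a cube of side $s$ is fine with probability at least $\frac12N_m(\eps/2)^{-m}$. A cube of side $N=N_m(\eps)$ contains $N^{m-o(1)}$ disjoint such cubes. By $(*)$, it fails to be fine with probability at most $\exp(-N^{c'})+mN^m\exp(-s^c)\le E_m^{-4}$, for some $c'>0$. This is $(F_m)$.

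Assume $(F_m)$, and let $N=N_m(\eps/2)$. We first fill a $J_{m+1}$-cube of side $N$, starting from a cube of side $E_{m-1}$ contained in $A$ and adding $O(N)$ faces. Each face is good with probability at least $\theta_m^{2^m}$, so this succeeds with probability at least $\exp(-N^{1+o(1)})$. By $(F_m)$, the next $NE_m^2$ layers in the new direction are all fine with high probability.

Now widen the box to $E_m$ in the other $m$ directions. Each of the at most $mE_m$ new faces contains $E_m^2$ disjoint $m$-cubes of side $N$. By $(*)$, it fails to be good with probability at most
\[
(1-\theta_m)^{E_m^2}+E_m^{O(1)}\exp(-N^c)=o(1/E_m).
\]
Since $\exp(-N^{1+o(1)})\ge1/N_{m+1}(\eps)$, we obtain $(S_{m+1})$.
\end{proof}

\section{Lower bounds}

The following proposition completes the proof of Theorem~\ref{main}.

\begin{prop}\label{lower}
Fix $\eps>0$. Uniformly in $L\le\exp_{(d-1)}((1-\eps)\Lambda)$, we have $\p([A]=[L]^d)\to0$ as $p\to0$.
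\end{prop}

Let $k$ be a large constant. For $|J|\ge2$, the \emph{$J$-process} is our model in the slab $\Z^J\times[k]^{J^c}$, with all sites outside the slab infected. Let $\pi$ be the projection of the slab to $\Z^J$, and write $\hat R=\pi^{-1}(R)$. If $R$ is a box, then infection started in $\hat R$ stays there, because any other site of the slab has at most $s_d$ infected neighbours.

\begin{defi}
A set is \emph{strongly connected} if it is connected by steps of length at most $2\rho$. A box $R\subset\Z^J$ is \emph{spanned} if it is the smallest box containing some strongly connected subset of $\pi[A\cap\hat R]$, the closure being taken in the $J$-process. We denote this event by $I^\times(R)$, and the longest side of $R$ by $\diam R$.
\end{defi}

The main work is the following estimate for pairs, in which $D:=p^{-2\rho}$.

\begin{prop}\label{planar}
Fix a pair $J$ and $\eps>0$. For every sufficiently large $k$ and all small $p$, every box $R\subset\Z^J$ with $D\le\diam R\le3D$ satisfies
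\[
\p(I^\times(R))\le\exp(-(2-\eps)\Lambda_J).
\]
\end{prop}

\subsection{The components process}
We use the standard algorithm of~\cite{AL,CC,BDMS,B}. Split a finite set of initially infected sites into singletons. Repeatedly merge two parts whose projected closures are within distance $2\rho$. The projected closure of each part is strongly connected, and has the same bounding box as the projection of the part. When the algorithm stops, no site is adjacent to two of the closures, so their union is the whole closure. This gives the following facts.
\begin{enumerate}
\item[(C1)] The bounding boxes of the strong components of the projected closure are spanned by disjoint subsets of $A$.
\item[(C2)] A spanned box is the root of a binary tree of spanned boxes whose leaves are points. The two children of a node are disjointly spanned and within distance $2\rho$, and the node is the smallest box containing both. In particular, if $R$ is spanned and $2\rho\le t\le\diam R$, then $R$ contains a spanned box with diameter in $[t,3t]$.
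\item[(C3)] For every $C$ there is $K$ such that, with probability at least $1-p^C$, a given box of side $p^{-C}$ contains no spanned box of diameter at least $K$. The same holds for the planar process started from $\pi A$.
\end{enumerate}
For (C3), use (C2) and a union bound, noting that a spanned box of diameter $t$ needs at least $t/(2\rho+1)$ sites of $A$.

\subsection{Barriers}
Until Section~\ref{sec:CC}, $J$ is a pair and we use the notation of Section~\ref{sec:const}. Let $Q\subset\Z^{d-2}$ be a box with sides at least $2\rho$. A site of $\Z^2\times Q$ has at most $\sigma-b$ neighbours outside this set. Therefore, with all outside sites infected,
\begin{equation}\label{project}
V\times Q\text{ is closed whenever $V$ is closed for the planar process.}
\end{equation}

A \emph{cluster} of a set of sites is a maximal subset whose projection is connected by steps of length at most $5\rho$. It is \emph{large} if it has more than $\alpha$ sites. Put $K_0:=5\rho(\rho+3)$.

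\begin{lemma}\label{strips}
Let $R$ be spanned. Then the sites of $A$ in any $K_0$ consecutive levels of $\hat R$ have a cluster of size at least $\alpha$, and those in any $K_0$ consecutive columns have a cluster of size at least $\beta$.
\end{lemma}

\begin{proof}
A site of the region has at most $r-\alpha$, respectively $r-\beta$, infected neighbours outside it. Without such a cluster nothing new is infected in the region, and the clusters are too small to cross it.
\end{proof}

Let $P=[u,v]\times Q$ be a box of rows with all sides at least $4\rho$, and assign a set $H_\omega\subset\Z$ to each corner $\omega$ of $P$. In the \emph{restricted process} on $\Z\times P$, all outside sites are infected, and a site whose row is within distance $\rho$ of $\omega$ may become infected only if its column is in $H_\omega$. Helping sets at $\omega$ refer to the orthant that points into $P$.

\begin{lemma}\label{seal}
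Let $A'$ be a finite set of sites, and let $\bar A$ be the planar closure of $\pi A'$. Assume that
\begin{enumerate}
\item[\textup{(i)}] within distance $K_0$ of the levels $u$ and $v$, there is no site of a large cluster of $A'$, and $\bar A$ agrees with $\pi A'$;
\item[\textup{(ii)}] $A'$ contains no $H_\omega$-helping set at any corner $\omega$.
\end{enumerate}
Then, in the restricted process started from $A'$, every infected site of $\Z\times P$ further than $K_0$ from the levels $u$ and $v$ projects into $\bar A$.
\end{lemma}

\begin{proof}
We first show that the closure of a set $Z\subset A'\cap(\Z\times P)$ with $|Z|\le\alpha$ stays within distance $\rho$ of $Z$. A site has $\sigma$ outside neighbours if its row is a corner, and fewer otherwise. So if anything is infected, then $|Z|=\alpha$ and $Z$ lies in the neighbourhood of a site $(x_0,\omega)$ with $\omega$ a corner. The infection stays in the rows within distance $\rho$ of $\omega$, since any other site has at most $\sigma$ neighbours in these rows or outside. It remains to bound the spread in $x$.
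\begin{itemize}
\item Suppose that $Z$ meets the row $\omega$. The first site infected off this row would have at most $(\sigma-1)+1+(\alpha-1)<r$ infected neighbours. So only the row $\omega$ changes, and (ii) applies.
\item Suppose that $Z$ misses the row $\omega$, so that it lies in column $x_0$, and that $\alpha\ge2$. A site outside this column has at most $\sigma+1<r$ infected neighbours.
\item Suppose that $Z$ misses the row $\omega$ and that $\alpha=1$. Each column reached is joined to $x_0$ by a chain in $H_\omega$ with steps at most $a$. So it is also reached by the process confined to the row $\omega$, and (ii) applies.
\end{itemize}

Now consider the clusters that come within $3\rho$ of level $u$ or $v$. By (i), they are not large, and their projections are more than $5\rho$ from each other and from the rest $V$ of $\bar A$. The set $V$ is closed for the planar process and is more than $3\rho$ from both levels, so $V\times Q$ is closed in $\Z\times P$ by~\eqref{project}. No site is adjacent to two of the sets formed by $V\times Q$ and the closures of these clusters. Their union is therefore closed, and the lemma follows.
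\end{proof}

The cube $[k]^{d-2}$ has several corners, and we block them separately. For a corner $\zeta$, and a multiple $m\in[k/2,k]$ of $4\rho$, let $Q_\zeta(m)$ be the subcube of side $m$ containing $\zeta$. Its corners other than $\zeta$ are \emph{inner corners}. To each of them we attach the subcube of $Q_\zeta(m)$ of side $4\rho$ containing it. For fixed $\zeta$, these \emph{corner cubes} are disjoint for different $m$. For any choice of the $m_\zeta$, the cubes $Q_\zeta(m_\zeta)$ cover $[k]^{d-2}$. When $d=2$ there is one $\zeta$ and there are no inner corners.

\subsection{Isotropic pairs}

\begin{proof}[Proof of Proposition~\ref{planar} for $a=b$]
Put $q=p^{-\alpha}$, and write the sides of a box $R$ as $x_Rq$ and $y_Rq$. The constants $\delta_0,B,T,k,\delta_1,\delta$ are chosen in this order. Let $\tilde g(x)=g(\max\{x,\delta_0\})$. Let $U(R)$ be the infimum of $\int\tilde g(y)\,dx+\tilde g(x)\,dy$ over non-decreasing paths from $(0,0)$ to $(x_R,y_R)$. For $S\subset R$,
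\begin{equation}\label{U1}
U(R)-U(S)\le\Delta(S,R):=\tilde g(y_S)(x_R-x_S)+\tilde g(x_S)(y_R-y_S).
\end{equation}
If $S$ has children $S_1,S_2$ in (C2), then
\begin{equation}\label{U2}
U(S)\le U(S_1)+U(S_2)+O(1/q).
\end{equation}
Indeed, follow a path for $S_1$, and then a translated path for $S_2$, truncated coordinatewise at $(x_S,y_S)$. This increases the coordinates of the second path and does not increase its increments.

For suitable $\delta_0$ and $B$, we also have
\begin{equation}\label{U3}
U(R)\ge2\mu_J-\eps\qquad\text{if }\diam R\ge Bq.
\end{equation}
To see this, choose $\delta_0<B_0<B$ with $2\int_0^{\delta_0}g+2\int_{B_0}^\infty g\le\eps$ and $Bg(B_0)\ge2\mu_J$. If the shorter side of $R$ is at most $B_0q$, then $U(R)\ge Bg(B_0)$. Otherwise, take the maximum of the path with $(\delta_0,\delta_0)$, extend it at both ends with slope one, and use~\eqref{muiso}.

From now on all boxes have diameter at most $3Bq$.

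\emph{Step 1: sealed layers.} A \emph{layer} consists of $T$ consecutive levels of $\hat R$, say $1,\dots,T$. We consider only the sites of $A$ in it. Let $u_\zeta$ be the number of consecutive rows $(1,\zeta),(2,\zeta),\dots$ that have upward helping sets. Define $v_\zeta$ in the same way from the top, with downward helping sets. The layer is \emph{sealed} if
\begin{enumerate}
\item[(a)] it has no large cluster;
\item[(b)] for each $\zeta$ there is $m_\zeta$ such that no row $(y,z)$, with $z$ an inner corner of $Q_\zeta(m_\zeta)$, has an upward or downward helping set;
\item[(c)] $u_\zeta+v_{\zeta'}\le T-4K_0$ for all $\zeta,\zeta'$.
\end{enumerate}
For a sealed layer, apply Lemma~\ref{seal} to each box $[u_\zeta+1,T-v_\zeta]\times Q_\zeta(m_\zeta)$, with all $H_\omega=\Z$. It gives $K_0$ consecutive levels in which the infected set projects into $\pi A$. By (a), no strongly connected infected set crosses them. So a spanned box has no sealed layer.

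Consider a layer of width $xq$ with $\delta_0\le x\le3B$. Condition (a) fails with probability $o(1)$. In (b), the values of $m$ succeed independently, each with probability bounded below in terms of $T$ and $B$. So (b) fails with a probability that is arbitrarily small for large $k$. By independence and~\eqref{g}, (c) fails with probability at most
\[
4^dTe^{-(T-4K_0)g(x)}+o(1).
\]
This is uniform in $x$, since the probabilities involved are monotone in $x$ and have continuous limits. Hence, for large $T$ and then large $k$,
\begin{equation}\label{layer}
\p(\text{the layer is not sealed})\le\tfrac14e^{-(1-\eps)T\tilde g(x)}.
\end{equation}
By monotonicity this also holds for $x<\delta_0$. Vertical layers are treated symmetrically.

\emph{Step 2: a small increment.} Let $S\subset R$ with $x_R+y_R\le x_S+y_S+\delta$. Pack disjoint horizontal layers into the levels of $R$ that miss $S$, and disjoint vertical layers into the columns of $R$ that miss $S$. Let $\mathcal D(S,R)$ be the event that none of them is sealed. It is independent of $A\cap\hat S$.

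The \emph{middle} of a layer is the part facing $S$. Let $G_j$ be the event that the middle of the $j$th layer is not sealed. Let $F_j$ be the event that this layer contains $\alpha$ sites of $A$, not all in the middle, whose projections are within distance $K_0$ of each other. If the layer is not sealed, then $G_j\cup F_j$ occurs. Also $\p(F_j)\le C(k,T)\delta$. The $G_j$ are independent, and so are the $F_j$ of each orientation. Expand $\bigcap_j(G_j\cup F_j)$ and use
\[
\p(X\cap Y\cap Z)\le\p(X)^{1-\eps}\p(Y)^{\eps/2}\p(Z)^{\eps/2}.
\]
For small $\delta$, by~\eqref{layer}, this gives
\begin{equation}\label{incr}
\p(\mathcal D(S,R))\le\prod_j\big(\p(G_j)^{1-\eps}+\p(F_j)^{\eps/2}\big)\le Ce^{-(1-2\eps)q\Delta(S,R)}.
\end{equation}

\emph{Step 3: induction.} We claim that there are constants $C_m$ such that
\[
\p(I^\times(R))\le q^{C_m}e^{-(1-2\eps)qU(R)}\qquad\text{if }x_R+y_R\le\delta_1+m\delta.
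\]
For $m=0$, let $t=\diam R$. Lemma~\ref{strips} bounds the probability by $(C(k)\delta_1)^{\lfloor t/K_0\rfloor}$, while $qU(R)\le2g(\delta_0)t$. So the claim holds for small $\delta_1$.

For the induction step we may assume that $x_R+y_R>\delta_1\ge2\delta$. Take a lowest node $S$ of the tree with $x_S+y_S>x_R+y_R-\delta$. The hypothesis applies to its children $S_1,S_2$, and both $I^\times(S_1)\circ I^\times(S_2)$ and $\mathcal D(S,R)$ occur. There are $q^{O(1)}$ choices of $S_1,S_2$. The claim now follows from BK, \eqref{incr}, \eqref{U1} and~\eqref{U2}.

Only boundedly many values of $m$ occur. A spanned box with diameter in $[D,3D]$ contains one with diameter in $[Bq,3Bq]$, for which there are $p^{-O(1)}$ choices. Since $\eps$ is arbitrary, \eqref{U3} completes the proof.
\end{proof}

\subsection{From two walls to one}
Let $a<b$. The next lemma is deterministic.

\begin{lemma}\label{onewall}
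Fix $\eps\in(0,1)$ and $T$, and let $W$ be sufficiently large. Let $\cZ$ be a labelled family of patches in $[W]\times\Z$, with at most $T$ different labels and at most $3bW$ sites in total. Let $H(\eta)$ be the set produced, with two walls, by the patches of label at most $\eta$. Then there are bricks of total cost at most $\cost(\cZ)+\eps W$ whose total capacity, at each time $\eta$, is at least the number of $H(\eta)$-helping sets minus $\eps W$.
\end{lemma}

\begin{proof}
We use large constants $s$ and $M$, and choose $s,M,W$ in this order. Move the patches so that their bands are at least $W^2$ apart, and let $X$ be their union. Work in a finite interval of rows extending $W^2$ beyond all the bands. Run the process with two walls, one infection at a time, in stages. In stage $t$ we add the patches with the $t$th smallest label $\tau_t$ and continue until the process stops. By Lemma~\ref{columns}, the columns of $H(\tau_t)$ are then full.

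\emph{Step 1: cutting the strip.} A site is \emph{remote} if no site of $X$ is within horizontal distance $s$ and vertical distance $2b$ of it. A column of $[W]$ is \emph{heavy} if more than $M$ sites of $X$ are within horizontal distance $s$ of it. There are $O(sW/M)$ heavy columns. At a given moment, a column is \emph{active} if it is in a wall, is heavy, or contains an infected remote site. An inactive column has at most $(4b+1)M$ infected sites.

Call two active columns \emph{linked} if they are joined by a chain of active columns with steps at most $a$. Initially the walls are not linked, as there are too few heavy columns. Let $f_0=0$, and let $f_t$ be the rightmost column linked to the left wall at the end of stage $t$. If the walls become linked during stage $t$, use instead the moment just before this happens, and stop the construction there. The non-empty intervals $(f_{t-1},f_t]$, and their analogues for the right wall, are called \emph{runs}.

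There are at most $2T$ runs, and they are disjoint. Every column of $H(\tau_t)$ is linked to a wall at the end of stage $t$. One infection activates at most one column. Hence all but at most $2a$ columns of $H(\tau_t)$ lie in runs of stages up to $t$.

\emph{Step 2: a brick for each run.} By reflection it suffices to treat a left run $(f,f']$, of stage $t$. Stop the process at the moment defining $f'$. The brick will occupy the columns $(f,f'+a]$, with wall $(f-a,f]$. It receives the restrictions of all patches to $(f,f']$, with their labels, and some \emph{extra} sites. Let $Y$ be the closure in this strip of the wall, the extra sites, and the restricted patches of label at most $\tau_t$.

The first extra sites are the infected sites in the inactive columns $(f',f'+a]$. There are $O(M)$ of them. By induction on time, $Y$ then contains every site of the run that is infected in the stopped process.

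Let $x$ be an active column of the run that is not heavy and is further than $s+a$ from both ends. It contains an infected remote site $(x,y)$. Put
\[
B=[x-s,x+s]\times[y-b,y+b],\qquad B^+=[x-s,x+s]\times[y-2b,y+2b].
\]
Let $G_x$ be the set of columns having an infected site in $B$, ordered by the time of the first such infection. Suppose that we add, as extra sites, the $a$ columns on each side of $B^+$ along the rows of $B^+$. These are $O(1)$ sites. We claim that:
\begin{enumerate}
\item[(A)] each column of $G_x$ lies in $Y$ along all the rows of $B^+$;
\item[(B)] $G_x$ is dense in $[x-s,x-a-1]$ or in $[x+a+1,x+s]$.
\end{enumerate}

Consider the first site of $B$ infected in a column of $G_x$. It is not in $X$. Its infected vertical neighbours, say $m\le b$ of them, lie in $B^+\setminus B$, all above $B$ or all below it. So it has at least $b+\alpha-m\ge\alpha$ infected horizontal neighbours. These lie in earlier columns of $G_x$ or in the added side columns. By induction those columns are in $Y$ along $B^+$, and sliding the window of $m$ sites proves (A).

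If (B) fails, each of the two intervals contains $a$ consecutive columns with fewer than $\alpha$ elements of $G_x$. These two groups are separated by at least $2a+1$ columns, one of which is $x\in G_x$. The earliest column of $G_x$ between them has neighbours in only one group. It thus has fewer than $\alpha$ earlier neighbours, a contradiction.

According to the alternative in (B), let $I_x=[x-s,x+a]$ or $I_x=[x-a,x+s]$. Choose a minimal subfamily of the $I_x$ with the same union. It covers no point three times, so all the runs together have $O(W/s)$ chosen intervals. We add the side columns only for the chosen $x$. Let $F$ consist of the columns of the brick that are
\begin{itemize}
\item within $s+2a$ of an end of the run, or
\item within $a$ of a heavy column, or
\item within $4a$ of an end of a chosen interval.
\end{itemize}
In each column of $F$, add $b$ consecutive extra sites.

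Every column of the run is within $a$ of an active one. So a column outside $F$ lies in a chosen interval, further than $4a$ from its ends. By (B), the union of the wall, $F$ and the chosen sets $G_x$ is dense in $(f-a,f'+a]$. By (A), each column of this union has $b$ consecutive sites in $Y$. Going from left to right, each has $\alpha$ full columns among the preceding $a$, and so becomes full. In particular, the last $a$ columns lie in $Y$.

Start from the single extra sites and the restricted patches of label at most $\tau_t$, and repeatedly merge two sets whose bands are within distance $2b$. The number of extra sites over all the runs is
\[
O\big(W/s+sW/M+T(s+M)\big)\le\eps W,
\]
so no two of the original patches are merged. Give each resulting set the label of its original patch, or $\tau_t$ if it has none. By Lemma~\ref{columns}(b), we obtain a brick born by time $\tau_t$.

\emph{Step 3: cost and capacity.} Splitting a patch among disjoint runs does not increase its cost, and each extra site adds at most one. This gives the bound on the cost. For $\eta\ge\tau_t$, the $a$ columns on each side of $(f,f']$ are full in the brick. Following the order of triggering, the brick therefore produces all of $H(\eta)\cap(f,f']$ by time $\eta$. Since helping is a local property, only $O(T)\le\eps W$ helping sets are lost.
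\end{proof}

\subsection{Anisotropic pairs}

\begin{proof}[Proof of Proposition~\ref{planar} for $a<b$]
Put $n=p^{-\alpha}\ell$, so that $e^{-\Lambda_J}=p^{\mu_Jn}$. We may assume that $\eps=(\beta-\alpha)/(T+1)$ for an integer $T$, and we set $\eta_t=\alpha+t\eps$. Thus $\eta_T=\beta-\eps$. The constants $B,W,k,K,K'$ are chosen in this order. The constants implicit in $O(\eps)$ depend only on the model.

\emph{Step 1: nested boxes.} In the tree of $R$, take a lowest node with width at least $Bn$ or height at least $p^{-\eta_T}$. Its width is at most $3Bn$ and its height at most $3p^{-\eta_T}$. By Lemma~\ref{strips}, a given such box of width at least $Bn$ is spanned with probability at most
\[
(Cp^\eps)^{\lfloor Bn/K_0\rfloor}\le p^{3\mu_Jn},
\]
if $B=B(\eps)$ is large. Otherwise we descend the tree, always to the taller child. This gives intervals of levels $Y_1\subset\dots\subset Y_T$ with $p^{-\eta_t}\le|Y_t|\le3p^{-\eta_t}$, and an interval $I$ of at most $4Bn$ columns, such that the following event $\mathcal E$ occurs:
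\begin{quote}
for each $t$, the projection of the closure $X_t$ of $A\cap\pi^{-1}(I\times Y_t)$ contains a strongly connected set meeting the top and bottom levels of $Y_t$.
\end{quote}
We may take $|I|$ divisible by $2aW$. There are $p^{-O(1)}$ choices of the intervals. So it suffices to fix them, discard the sites of $A$ outside $\pi^{-1}(I\times Y_T)$, and prove that $\p(\mathcal E)\le p^{(2\mu_J-O(\eps))n}$.

\emph{Step 2: types of blocks.} Split $I$ into \emph{blocks} of $W$ columns. In each block, split $\pi A$ into patches by cutting wherever consecutive occupied rows are more than $2b$ apart. Label each patch by the least $\eta_t$ such that its band meets $Y_t$. For every column, add also an artificial patch of $\alpha$ consecutive sites with label $\alpha$, which costs nothing.

Consider the columns produced in the block, with two walls, at the times $\eta_1,\dots,\eta_T$. Recording one patch for each column added, by a fixed rule, we select at most $W$ genuine patches which, with the artificial ones, produce the same columns at these times. If the selected patches have at most $2bW$ sites in total, the \emph{type} of the block is this labelled family, including the artificial patches, up to vertical translations. Otherwise the type is \emph{full}: one patch of $b$ consecutive sites in each column, with label $\alpha$.

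There are boundedly many types, the types of different blocks are independent, and
\begin{equation}\label{type}
\p(\text{a given block has type }\cZ)\le Cp^{\cost(\cZ)}.
\end{equation}
Indeed, the genuine patches are disjoint subsets of $\pi A$, which has density at most $k^dp$, and a patch of label $\eta_t$ has $O(p^{-\eta_t})$ positions. Take a union bound over the positions of the patches of positive cost. For the full type, $\pi A$ contains $2bW$ points forming at most $W$ groups of bounded height. This has probability $O(p^{2bW-\beta W})=O(p^{bW})$, which suffices.

Let $H_t\subset I$ be the union, over the blocks, of the sets produced by their types at time $\eta_t$. Because of the artificial patches,
\begin{equation}\label{deficit}
\text{a column outside $H_t$ has at most $b-1$ neighbours in $H_t$ or outside its block.}
\end{equation}
So a patch with at most $\alpha$ points infects nothing outside the columns $H_t$. By~\eqref{project} and Lemma~\ref{columns}(b),
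\begin{equation}\label{confined}
\pi X_t\subset(H_t\times\Z)\cup\pi A\quad\text{outside the bands of patches with more than $\alpha$ points.}
\end{equation}

\emph{Step 3: inner corners.} Split $I$ also into intervals $I'$ of $2a$ columns. For a corner cube $Q'$, call the region $I'\times Y_T\times Q'$ \emph{busy} if one of its sites has $\beta$ neighbours in $A$ within the region. This has probability $O(p^\eps)$. A site of the region has at most $r-\beta$ infected neighbours outside it, so nothing new is infected in a region that is not busy.

Fix $\zeta$. If each value of $m$ has more than $\eps n$ busy regions, then at least $\eps nk/(10\rho)$ of $O(n)$ independent regions are busy. This has probability at most
\[
2^{O(n)}(Cp^\eps)^{\eps nk/(10\rho)}\le p^{3\mu_Jn}
\]
for large $k$. So we may assume that for each $\zeta$ there is a cube $Q_\zeta=Q_\zeta(m_\zeta)$ with at most $\eps n$ busy regions. Let $H'_\zeta$ be the set of their columns. The number of $H'_\zeta$-helping sets is $O(\eps)n$.

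\emph{Step 4: many helping sets are needed.} We claim that, outside an event of probability $\exp(-\Omega(p^{-\alpha-\eps/2}))$, the event $\mathcal E$ implies that
\begin{equation}\label{capacity}
\text{for each $t$, there are at least $(\eta_t-\alpha-O(\eps))n$ sets that are $H_t$-helping.}
\end{equation}
Fix $t$, and fix possible values of $H_t$, the $m_\zeta$ and the $H'_\zeta$. There are $2^{O(n)}$ choices. Assign $H_t$ to the corner $\zeta$ of $Q_\zeta$, and $H'_\zeta$ to its inner corners. If~\eqref{capacity} fails for these values, then for each $\zeta$ the corners of $Q_\zeta$ have in total at most $(\eta_t-\alpha-\eps)n$ upward helping sets per level, and as many downward ones.

Take $K$ from (C3) and $K'$ much larger. Call a level \emph{clean} if no square of side $K'$ within distance $K'$ of it contains the projections of $\alpha+1$ sites of $A$. A clean level is an \emph{upward barrier} for $\zeta$ if $A$ contains none of the upward helping sets just counted. \emph{Downward barriers} are defined similarly. By Harris, a given level is a barrier of a given kind with probability at least
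\[
(1-p^{\alpha+1})^{O(n)}(1-p^\alpha)^{(\eta_t-\alpha-\eps)n}\ge\tfrac12p^{\eta_t-\alpha-\eps}.
\]
These events are independent for levels $10K'$ apart.

Split $Y_t$ into slices of $p^{-(\eta_t-\alpha)+\eps/2}$ levels. With probability $1-o(1)$, a given slice has both of the following properties, which depend only on its own sites.
\begin{enumerate}
\item[(a)] The planar closure $\bar A$ of its projected sites has no strong component of diameter at least $K$.
\item[(b)] For each $\zeta$, it has an upward barrier $u_\zeta$ in its bottom third and a downward barrier $v_\zeta$ in its top third, both further than $5K'$ from its boundary.
\end{enumerate}
There are $\Omega(p^{-\alpha-\eps/2})$ slices, which is much more than $n$. So, outside an event of the stated probability, such a slice exists for every choice of the fixed values. It remains to show that, for the true values, such a slice contradicts $\mathcal E$.

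By cleanliness, neither a large cluster nor the band of a patch with more than $\alpha$ points comes within $2K_0$ of a barrier. By~\eqref{confined}, a newly infected site of $X_t$ that is within $\rho$ of a barrier and outside the columns $H_t$ must project into $\pi Z$, for a cluster $Z$ with $|Z|\le\alpha$. Consider the first newly infected site over $\pi Z$ outside the columns $H_t$. It has at most $\sigma-b$ neighbours outside the slab. It has at most $b-1$ in the columns $H_t$, by~\eqref{deficit}. Its other infected neighbours lie in $Z$, by~\eqref{confined}. The total is less than $r$, so there is no such site.

Together with Step~3, this shows that $X_t$ obeys the rules of the restricted process on each box $[u_\zeta,v_\zeta]\times Q_\zeta$. Condition (i) of Lemma~\ref{seal} holds by (a) and cleanliness, since each point of $\bar A\setminus\pi A$ is within $K$ of a large cluster. Condition (ii) holds by (b). So, on the middle quarter of the slice, $\pi X_t\subset\bar A$. By (a), this contradicts $\mathcal E$, and the claim follows.

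\emph{Step 5: conclusion.} Assume~\eqref{capacity}. Apply Lemma~\ref{onewall}, with $\eps/B$ and $T+1$ labels, to the type of each block; this determines $W$. The helping sets near the ends of blocks number $O(Bn/W)\le\eps n$. We obtain bricks whose total capacity at every time $\eta$ is at least $(\eta-\alpha-O(\eps))n$. Their total cost exceeds that of the types by $O(\eps)n$.

One more brick, with $O(\eps)n$ columns all produced at time $\alpha$, costs $O(\eps)n$ and turns this collection into a plan of size $n$. By~\eqref{muani}, the types have total cost at least $(2\mu_J-O(\eps))n$. By~\eqref{type} and independence, this has probability at most
\[
e^{O(n)}p^{(2\mu_J-O(\eps))n},
\]
as required.
\end{proof}

\subsection{The Cerf--Cirillo induction}\label{sec:CC}
We finish with a version of the slicing argument of~\cite{CC,CM}, using thick slices as in~\cite{BBM}.

\begin{proof}[Proof of Proposition~\ref{lower}]
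Choose $k$ so that Proposition~\ref{planar} holds for all pairs. Define
\[
D_2=D,\quad N_2=e^{(1-\eps)\Lambda},\qquad D_{m+1}=N_m/3,\quad N_{m+1}=\exp\big(N_m/(\log N_m)^2\big).
\]
We prove the following for all $J$ with $|J|=m\ge2$, by induction on $m$.
\begin{enumerate}
\item[(i)] $\chi_J:=\sum_R(\diam R)^{2d}\,\p(I^\times(R))\to0$, where the sum is over the boxes $R\subset\Z^J$ of diameter at most $D_m$, up to translation.
\item[(ii)] With probability at least $1-(\log N_m)^{-2}$, the cube $[N_m]^J$ contains no spanned box of diameter greater than $D_m$.
\end{enumerate}
Let $m=2$. Boxes of bounded diameter contribute $O(p)$ to $\chi_J$, and (C3) handles the others. By (C2) and Proposition~\ref{planar}, the event in (ii) fails with probability at most $9D^2N_2^2e^{-(2-\eps)\Lambda}\le e^{-\eps\Lambda/2}$.

Now let $|J|=m+1$. Let $R\subset\Z^J$ have diameter $t\in[2,N_m]$, attained in direction $l$. Cut $\hat R$ into slices of thickness $k$ in this direction, and run the $J'$-process in each, where $J'=J\setminus\{l\}$. These processes are independent, and their closures contain the corresponding parts of $[A\cap\hat R]$.

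Group the slices into stacks of $T=\lceil\log t\rceil$. If $R$ is spanned, a strongly connected infected path crosses each stack. Erasing loops, we find in each stack a sequence of $T$ distinct strong components of the slice processes, in which consecutive ones lie in adjacent slices and have bounding boxes within distance $2\rho$. By (C1), these boxes are disjointly spanned.

By (ii), the probability that some component in the stack has diameter greater than $D_m$ is at most $T(\log N_m)^{-2}\le1/4$. Next to a box $S$, a box $S'$ of given shape has $O((\diam S\cdot\diam S')^m)$ positions. So by BK and (i), a sequence of boxes of diameter at most $D_m$ exists with probability at most $t^d(C\chi_{J'})^T\le1/4$. The stacks are independent, and a spanned box needs a site of $A$. Hence
\[
\p(I^\times(R))\le\min\big\{(kt)^dp,\;2^{-\lfloor t/(k\lceil\log t\rceil)\rfloor}\big\}.
\]
Dominated convergence gives (i) for $J$. By (C2), the event in (ii) fails with probability at most
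\[
N_{m+1}^{2d}\exp\big(-\Omega(N_m/\log N_m)\big)\le1/N_{m+1}.
\]
This completes the induction.

Finally, take $J=[d]$. If $[A]=[L]^d$, then $[L]^d$ is spanned. By (i) and (ii), this has probability $o(1)$, uniformly in $L\le N_d$. Since $N_d\ge\exp_{(d-1)}((1-2\eps)\Lambda)$ and $\eps$ is arbitrary, the proposition follows.
\end{proof}

\section{Future work}

Theorem~\ref{main} covers the whole range of~\eqref{coarse}, but says nothing about $a_d<r\le s_d$. There, to our knowledge, even the order of magnitude is open in general; see~\cite{B3,Bstable} for results in three dimensions.

Within our range, Theorem~\ref{explicit} leaves two questions about the value of $\mu$. When $a_1=a_2$ and $i=1$, the argument for part (a) gives $\mu=\int_0^\infty g$ provided that $g$ is convex, which we have not proved. When $a_1<a_2$ and $i<a_1$, we know no closed formula.

\begin{problem}
Evaluate~\eqref{muani} for $\alpha<a$. Is the infimum approached by bricks that produce all their columns at birth, and is the minimum defining $\mu$ always attained at $J=\{1,2\}$?
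\end{problem}

\begin{thebibliography}{99}

\bibitem{AL} M. Aizenman and J. L. Lebowitz, Metastability effects in bootstrap percolation, \emph{J. Phys. A} 21 (1988).

\bibitem{BBMS} P. Balister, B. Bollob\'as, R. Morris and P. Smith, Universality for monotone cellular automata, arXiv:2203.13806.

\bibitem{BBDM} J. Balogh, B. Bollob\'as, H. Duminil-Copin and R. Morris, The sharp threshold for bootstrap percolation in all dimensions, \emph{Trans. Amer. Math. Soc.} 364 (2012).

\bibitem{BBM} J. Balogh, B. Bollob\'as and R. Morris, Bootstrap percolation in three dimensions, \emph{Ann. Probab.} 37 (2009).

\bibitem{B3} D. Blanquicett, Anisotropic bootstrap percolation in three dimensions, arXiv:1908.11556.

\bibitem{B} D. Blanquicett, The $d$-dimensional bootstrap percolation models with threshold at least double exponential, arXiv:2201.09029.

\bibitem{Bstable} D. Blanquicett, Three-dimensional 2-critical bootstrap percolation: the stable sets approach, arXiv:2201.11365.

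\bibitem{Duarte} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, The sharp threshold for the Duarte model, arXiv:1603.05237.

\bibitem{BDMS} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, Universality for two-dimensional critical cellular automata, \emph{Proc. Lond. Math. Soc.} 126 (2023).

\bibitem{CC} R. Cerf and E. N. M. Cirillo, Finite size scaling in three-dimensional bootstrap percolation, \emph{Ann. Probab.} 27 (1999).

\bibitem{CM} R. Cerf and F. Manzo, The threshold regime of finite volume bootstrap percolation, \emph{Stochastic Process. Appl.} 101 (2002).

\bibitem{CLR} J. Chalupa, P. L. Leath and G. R. Reich, Bootstrap percolation on a Bethe lattice, \emph{J. Phys. C} 12 (1979).

\bibitem{DE} H. Duminil-Copin and A. C. D. van Enter, Sharp metastability threshold for an anisotropic bootstrap percolation model, arXiv:1010.4691.

\bibitem{DEH} H. Duminil-Copin, A. C. D. van Enter and T. Hulshof, Higher order corrections for anisotropic bootstrap percolation, arXiv:1611.03294.

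\bibitem{DH} H. Duminil-Copin and I. Hartarsky, Sharp metastability transition for two-dimensional bootstrap percolation with symmetric isotropic threshold rules, arXiv:2303.13920.

\bibitem{EF} A. C. D. van Enter and A. Fey, Metastability thresholds for anisotropic bootstrap percolation in three dimensions, arXiv:1110.0733.

\bibitem{EH} A. C. D. van Enter and T. Hulshof, Finite-size effects for anisotropic bootstrap percolation: logarithmic corrections, \emph{J. Stat. Phys.} 128 (2007).

\bibitem{G} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.

\bibitem{H} A. E. Holroyd, Sharp metastability threshold for two-dimensional bootstrap percolation, \emph{Probab. Theory Related Fields} 125 (2003).

\bibitem{HLR} A. E. Holroyd, T. M. Liggett and D. Romik, Integrals, partitions, and cellular automata, \emph{Trans. Amer. Math. Soc.} 356 (2004).

\end{thebibliography}

\end{document}
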